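\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\cas}{\mathsf{c}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
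\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{The least degree of a Schottky relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homogeneous polynomial in theta constants, of any orders and
with any rational characteristics, which vanishes on all Jacobians of genus
$g$ and has degree at most $c\sqrt g$, vanishes on the whole Siegel space.
Here $c>0$ is an absolute constant. Nontrivial relations of degree at most
$12\sqrt g$ exist for all large $g$, so the order $\sqrt g$ is exact.

The main step is that the theta series of \textit{all} even lattices of rank
$n$, whatever their determinants, are linearly independent on Jacobians of
genus $O(n^2)$. We obtain this by expanding at maximally degenerate curves,
where the coefficients are sums attached to graphs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Schottky problem asks for the equations of the locus $\J_g$ of period
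matrices of smooth curves of genus $g$ inside the Siegel upper half space
$\fH_g$. The classical answers are polynomials in the theta constants
$$
\theta[a,b](m\Omega)=\sum_{x\in\Z^g+a}
\exp(\pi i m\,x^t\Omega x+2\pi i\,x^tb),
\qquad a,b\in\Q^g,\ m\in\Q_{>0}.
$$
We call a homogeneous polynomial in finitely many of these a
\textit{Schottky relation} if it vanishes on $\J_g$ but not on all of $\fH_g$.
Schottky found one of degree $16$ for $g=4$, and Igusa \cite{Ig} identified it
with a multiple of the difference of the theta series of the two even
unimodular lattices of rank $16$. In higher genus, relations come from the
Schottky--Jung identities (cf.\ \cite{vG}). Explicit ones are given in
\cite{FGSM}, with degrees which grow very fast with $g$.

In this paper we determine the order of the least degree $d(g)$ of a Schottky
relation. There is an absolute constant $c>0$ such that, for all large $g$,
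$$
c\sqrt g<d(g)\le 12\sqrt g
$$
(Corollary \ref{main}). The lower bound does not depend on the orders or
characteristics which are used. It also applies to twice the weight of any
nonzero Siegel modular form which vanishes on $\J_g$, for \textit{any}
congruence subgroup (Corollary \ref{lower}). The upper bound is attained in
level one. Thus raising the level can lower the weight of the first equation
by at most a constant factor.

Two lines of earlier work are closest to ours.

\begin{enumerate}
\item \label{stable}
\textit{Stable Schottky forms.}
Grushevsky and Salvati Manni \cite{GSM} showed that the above difference of
theta series does not vanish on $\J_5$. Codogni and Shepherd-Barron
\cite{CSB} then obtained that no fixed nontrivial combination of theta series
of even unimodular lattices vanishes on $\J_g$ for all $g$; see \cite{Cod} for
the contrasting hyperelliptic case. They raised the question of finding the
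genus in which the vanishing stops, and Carpi and Codogni \cite{CC} recently
recorded that no effective way to compute it is known. These works concern
level one. For linear independence on the whole of $\fH_g$, see \cite{Mu}.

\item \label{cft}
\textit{Partition functions in higher genus.}
Friedan and Shenker \cite{FS} proposed to recover a conformal field theory
from the behaviour of its partition functions at degenerate curves. Gaberdiel
and Volpato \cite{GV} extracted traces of Casimir operators in this way, and
used them to recover the current algebra.
\end{enumerate}

We answer the question in \eqref{stable} with the optimal order: the theta
series of the even lattices of rank $n$, unimodular or not, are linearly
independent on $\J_g$ as soon as $g\ge Cn^2$ (Theorem \ref{indep}). The proof
does not use the results in \eqref{stable}. It uses the mechanism of
\eqref{cft}, through the formula of Tuite and Welby \cite{TW} for the partition
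function of a lattice vertex operator algebra.

By that formula, a relation on $\J_g$ annihilates certain sums attached to
graphs of size at most $g$. Our task is to find such a sum, of size $O(n^2)$,
which singles out one lattice. We put a reduced system of vectors on $n$ loops
and join each pair of loops by a bounded number of edges, which measure the
inner product. In general these edges also change the vectors. A lexicographic
choice of the vectors rules this out, whatever their lengths are. The roots
need a separate argument from invariant theory, and $n$ further loops detect
the part of the lattice which the chosen vectors do not generate.

We carry this out in Section \ref{sec.even}. In Section \ref{sec.level} we
reduce relations of arbitrary level to the case of even lattices, at the cost
of doubling the rank. In Section \ref{sec.exist} we produce relations by
counting dimensions.

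We work over $\C$. All lattices are positive definite, and all constants
implied by $O(\cdot)$ are absolute.

\section{Theta series of even lattices on the Jacobian locus}\label{sec.even}

For a vector $\alpha$ of a Euclidean space we put
$Q(\alpha)=\langle\alpha,\alpha\rangle/2$. For a tuple $X=(x_1,\dots,x_g)$ of
vectors, $T(X)$ is its Gram matrix. We write
$\e(T)=\exp(\pi i\tr(T\Omega))$, so that the theta series of a lattice
$\Lambda$ is
$$
\Theta_\Lambda=\sum_{X\in\Lambda^g}\e(T(X)).
$$
In this section $\Lambda$ runs over the even lattices of a fixed rank $n\ge1$.

\subsection{Amplitudes}

We need the following standard properties of the lattice vertex operator
algebra $V=V_\Lambda$ (cf.\ \cite{FLM,FHL,Li}). We write
$Y(v,z)=\sum v_{(m)}z^{-m-1}$, and $L(m)$ for the Virasoro operators.

\begin{itemize}
\item We have $V=\bigoplus_{\alpha\in\Lambda}M\otimes e^\alpha$, where $M$ is
the polynomial algebra on the $h(-m)$ with $h\in\Lambda\otimes\C$ and $m\ge1$.
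Let $V_a$ be the part of weight $a$ and $V_a^\alpha=V_a\cap(M\otimes e^\alpha)$.
We call $\alpha$ the \textit{momentum}. The space $V_a^\alpha$ is $0$ if
$Q(\alpha)>a$, and is $\C e^\alpha$ if $Q(\alpha)=a$.

\item For $v\in V_b^\gamma$, the zero mode $o(v)=v_{(b-1)}$ maps $V_a^\alpha$
to $V_a^{\alpha+\gamma}$. It is $\varepsilon(\gamma,\alpha)$ times a map given
by a formula which involves only $v$, $\alpha$ and the Euclidean structure.
Here $\varepsilon$ is any bimultiplicative sign with
$\varepsilon(\alpha,\alpha)=(-1)^{Q(\alpha)}$. Changing $\varepsilon$ amounts
to rescaling the $e^\alpha$.

\item There is a nondegenerate symmetric invariant form $(\ ,\ )$ with
$(\vac,\vac)=1$. It pairs $V_b^\gamma$ with $V_b^{-\gamma}$, and the adjoint of
$h(m)$ is $-h(-m)$. We put $\cas_b=\sum v\otimes v^*\in V_b\otimes V_b$, the
sum being over dual bases.

\item $V_1$ is a reductive Lie algebra with $[x,y]=x_{(0)}y$ and invariant form
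$\langle x,y\rangle=-(x,y)$. Its derived algebra $\fg_\Lambda$ has the simply
laced root system $R(\Lambda)=\{\alpha\mid Q(\alpha)=1\}$, and its center is
the orthogonal complement of the roots in $\Lambda\otimes\C$. Inner
automorphisms of $\fg_\Lambda$ extend to automorphisms of $V$.
\end{itemize}

The correlators $(\vac,Y(v_1,z_1)\cdots Y(v_p,z_p)\vac)$ are expansions of
elements of
$$
\mathcal{R}_p=\C[z_1,\dots,z_p][(z_i-z_j)^{-1}\mid i<j].
$$
The partition function of genus $g$ is the power series
$$
Z_\Lambda=\sum_{b_1,\dots,b_g\ge0}\rho_1^{b_1}\cdots\rho_g^{b_g}
\sum_{v_1,\dots,v_g}
\Bigl(\vac,\prod_{i=1}^gY(v_i,w_i)Y(v_i^*,w_{-i})\vac\Bigr),
$$
where $v_i$ runs over a basis of $V_{b_i}$. For distinct points $w_{\pm i}$ and
small $\rho_i\ne0$, let $\Omega(w,\rho)\in\J_g$ be the period matrix of the
curve obtained from $\mathbb{P}^1$ by sewing a handle with parameter $\rho_i$
at each pair $w_i,w_{-i}$. At $\rho=0$ this curve degenerates to a rational
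curve with $g$ nodes.

\begin{Fac}[{\cite[Proposition 6.9]{TW}, see also \cite{Tu}}]\label{sewing}
There is a power series $Z_0$, independent of $\Lambda$, such that
$Z_\Lambda=Z_0^{\,n}\cdot\Theta_\Lambda(\Omega(w,\rho))$ as power series in
$\rho_1,\dots,\rho_g$.
\end{Fac}

\begin{Def}
Consider a product of $m$ factors of the form
$$
\Tr_{V_a}\bigl(o(v_1)\cdots o(v_p)\bigr)
$$
and of any number of factors $\langle[x,y],z\rangle$ with $x,y,z\in V_1$.
Each variable occurs once and has a prescribed weight. Group all the variables
into $l$ pairs of equal weights, and substitute the corresponding $\cas_b$ into
each pair. The result is a function of $\Lambda$, to which we assign the size
$m+l$. An \textit{amplitude of size at most $g$} is a finite linear combination
of such functions with $m+l\le g$.
\end{Def}

Thus each term is attached to a graph, in which the traces are loops, the
brackets are trivalent vertices, and the pairs are the edges joining them.
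Note that the weights do not enter the size.

\begin{Lem}\label{kill}
If a finite sum $\sum c_\Lambda\Theta_\Lambda$ vanishes on $\J_g$, then
$\sum c_\Lambda\Phi(\Lambda)=0$ for every amplitude $\Phi$ of size at most $g$.
\end{Lem}

\begin{proof}
Call a multilinear form on $V_{b_1}\times\dots\times V_{b_p}$, defined for all
$\Lambda$, \textit{universal} if it is obtained by applying to the correlator a
linear functional on $\mathcal{R}_p$ which does not depend on $\Lambda$. By
Fact \ref{sewing} we have $\sum c_\Lambda Z_\Lambda=0$. Taking coefficients in
$\rho$ gives
$\sum c_\Lambda B(\cas_{b_1}\otimes\dots\otimes\cas_{b_g})=0$ for every
universal $B$. As $\cas_0=\vac\otimes\vac$, the same holds with fewer than $g$
factors.

The forms $(\vac,v_{1\,(m_1)}\cdots v_{p\,(m_p)}\vac)$ are universal, and in
particular so is $\langle[x,y],z\rangle$. Universality is preserved by
permuting the variables, by locality, and by applying $L(-1)$ to a variable,
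which differentiates the correlator. It is also preserved by products in
disjoint sets of variables. Indeed, replace $z_i$ by $z_i+t$ for the variables
of the first set and expand at $t=\infty$. By associativity we get
$(\vac,Y(u,t)u')$, where $u$ and $u'$ are obtained by applying the two sets of
vertex operators to $\vac$. Their components of weights $a$ and $a'$ contribute
a multiple of $t^{-a-a'}$, so the constant term is the product of the two
correlators.

It remains to write each trace as a sum of universal forms with two extra
variables, into which some $\cas_b$ is substituted. This is clear for $a=0$.
For $a\ge1$ we have the orthogonal decomposition
$V_a=\bigoplus_{b=1}^aL(-1)^{a-b}U_b$ with $U_b=V_b\cap\ker L(1)$. On $U_b$, the
map $L(-1)^j$ multiplies the form by a positive constant $\kappa_{b,j}$ which
depends only on $b$ and $j$. If $\mathsf{u}_b=\sum u\otimes u^*$ is the sum over
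dual bases of $U_b$, then
$$
\cas_a=\sum_{b+j=a,\ b\ge1}\kappa_{b,j}^{-1}
\bigl(L(-1)^j\otimes L(-1)^j\bigr)\mathsf{u}_b .
$$
This system is triangular, so $\mathsf{u}_b$ is a fixed combination of the
tensors $(L(-1)^j\otimes L(-1)^j)\cas_{b-j}$. For $u\in U_b$ we have
$L(-1)^ju=j!\,u_{(-j-1)}\vac$, and the adjoint of $u_{(m)}$ is
$(-1)^bu_{(2b-2-m)}$. Hence, for $X=o(v_1)\cdots o(v_p)$,
$$
\Tr_{V_a}X=\sum_{b+j=a,\ b\ge1}\frac{(-1)^b(j!)^2}{\kappa_{b,j}}
\sum_u\bigl(\vac,u^*_{(2b+j-1)}X\,u_{(-j-1)}\vac\bigr),
$$
which has the required shape.
\end{proof}

\subsection{Trivalent graphs and root systems}

Amplitudes are built from tensors which are invariant under $\Aut(V)$, and this
group does not preserve momenta when $\Lambda$ has roots. In this subsection we
show that momenta can nevertheless be measured, at a bounded cost each time.

A \textit{diagram} is a finite graph with trivalent vertices, a cyclic order at
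each vertex, and $\nu$ numbered free ends, called legs. Let $\mathfrak{a}$ be a
Lie algebra with a nondegenerate invariant form. The \textit{value} of the
diagram is the element of $\mathfrak{a}^{\otimes\nu}$ obtained by putting the
inverse of the form on each edge and contracting with $\langle[x,y],z\rangle$
at each vertex. We use the form to identify tensors with multilinear maps. On a
simply laced semisimple algebra we normalize it so that the roots have norm
$2$, as in $V_1$.

\begin{Lem}\label{diagram}
Let $\fg$ be a simply laced semisimple Lie algebra of rank at most $n$, and let
$t\in\fg^{\otimes\nu}$ be invariant under $\Aut(\fg)$. There is a linear
combination of diagrams with $O(\nu+n^2)$ edges whose value in $V_1$ is $t$
whenever $\fg_\Lambda\cong\fg$, and is $0$ whenever $\fg_\Lambda$ has no ideal
isomorphic to $\fg$.
\end{Lem}

That diagrams span the invariants of a fixed algebra is a case of a theorem of
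Schrijver \cite{Sch}, and the identities for the classical algebras used below
are standard (cf.\ \cite{Cvi}). What we need is the bound on the size.

\begin{proof}
We first treat a simple, simply laced algebra $\fs$. We will use that the
number of irreducible constituents of $\fs^{\otimes2}$ and of $\fs^{\otimes3}$
is bounded independently of $\fs$.

\begin{Claim}[Simple algebras]\label{simple}
Every $\Aut(\fs)$-invariant tensor in $\fs^{\otimes\nu}$ is a combination of
values of diagrams with $O(\nu)$ vertices.
\end{Claim}

\begin{proof}[Proof of Claim \ref{simple}]
First fix $\fs$, with compact real form $\mathfrak{k}$ and structure tensor
$f\in\bigwedge^3\mathfrak{k}$. The stabilizer of $f$ in $O(\mathfrak{k})$ is
$\Aut(\mathfrak{k})$. So an invariant tensor $t$ defines a continuous
equivariant map $uf\mapsto ut$ on the orbit $O(\mathfrak{k})f$. By the
Stone--Weierstrass theorem and averaging, this map is a uniform limit of
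equivariant polynomial maps on $\bigwedge^3\mathfrak{k}$. Those are
combinations of diagrams, by the first fundamental theorem for the orthogonal
group. Their values at $f$ form a linear subspace, which therefore contains
$t$. By the theorems of Hilbert and Weyl \cite{We}, the invariants of any number
of vectors of $\fs$ are generated in degrees bounded in terms of $\fs$. This
proves the claim with a constant depending on $\fs$. So we only need a uniform
constant for $\mathfrak{sl}_N$ with $N\ge3$ and for $\mathfrak{so}_N$ with
$N\ge10$ even. In both cases the invariant multilinear forms are combinations
of products of traces $\tr(x_1\cdots x_p)$ (cf.\ \cite{Pr}).

For $\mathfrak{sl}_N$ put $d(x,y,z)=\tr(xyz+zyx)$. We decompose a product $xy$
into its commutator part, its traceless symmetric part and its scalar part.
Repeating this, a trace of length $p$ becomes a combination of contractions of
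at most $p$ copies of $f$ and $d$. The automorphism $x\mapsto-x^t$ fixes $f$ and
changes the sign of $d$, so we only need the terms with an even number of
copies of $d$. The tensor $d\otimes d$ is a nonzero multiple of the projection
of $\mathrm{Sym}^3\fs$ onto its invariants. This projection is a polynomial of
bounded degree in the Casimir operator, hence a combination of diagrams of
bounded size.

For $\mathfrak{so}_N$, the identity
$\tr(\mathrm{ad}\,x)^4=(N-8)\tr x^4+3(\tr x^2)^2$ expresses the polarization of
$\tr x^4$ by diagrams of bounded size. This tensor gives the symmetrized product
of three skew matrices, which is again skew. Exchanging two adjacent letters
changes a trace by a shorter trace containing a commutator. Hence a trace of
length $p\ge4$ is a combination of shorter traces, each with a bounded number
of vertices attached. The traces of length $2$ and $3$ are multiples of the form
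and of $f$, so induction on $p$ finishes the proof.
\end{proof}

Let $\Delta=\sum\mathrm{ad}\,x\otimes\mathrm{ad}\,x^*$, the sum being over dual
bases. If $\fs$ has Coxeter number $h$, the $(-2h)$-eigenspace of $\Delta$ on
$\fs\otimes\fs$ is the line of invariants. At most three types have a given $h$.
So there is a polynomial $p_h$ of bounded degree, with $p_h(0)=0$, such that
$p_h(\Delta)$ is the projection onto this line for each of these types. It is a
combination of connected diagrams. We use it in two ways.

First, after regrouping its four legs, $(\dim\fs)\,p_h(\Delta)$ is the identity
of $\fs\otimes\fs$. Attaching it to legs of two components of a diagram joins
them without changing the value in $\fs$. Components without legs are scalars.
So for $\nu\ge1$ the diagrams in Claim \ref{simple} can be taken connected.

Second, the partial trace of $p_h(\Delta)$ acts on $\fs$ by $1/\dim\fs$, and
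types with the same $h$ have different dimensions. The Casimir operator acts on
the center of $V_1$ by $0$, and on a simple ideal by twice its Coxeter number,
which is $O(n)$. By interpolation, for each type there is a combination $\pi$ of
connected diagrams with $O(n)$ vertices whose value in every $V_1$ is the
projection onto the sum of the ideals of that type.

Let $t'\in\fs^{\otimes\nu'}$ be $\Aut(\fs)$-invariant. It has a well-defined
copy $t'_{\fs'}$ in each ideal $\fs'\cong\fs$ of $V_1$. We write $t'$ by
connected diagrams and attach $\pi$ to one leg; for $\nu'=0$ we use the trace of
$\pi$ instead. This shows that
\begin{equation}\label{ideal.sum}
\sum_{\fs'\cong\fs}t'_{\fs'}
\end{equation}
is given, for all $\Lambda$ at once, by diagrams with $O(\nu'+n)$ vertices.

Now let $\fg=\fs_1\oplus\dots\oplus\fs_m$, where $m\le n$. The tensor $t$ is a
sum of terms which, up to the order of the factors, have the form
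$t_1\otimes\dots\otimes t_m$ with $t_i$ an $\Aut(\fs_i)$-invariant tensor of
$\fs_i$. For each term consider
$\sum_\sigma\bigotimes_i(t_i)_{\sigma(i)}$, where $\sigma$ runs over the
\textit{injective} assignments of ideals $\sigma(i)\cong\fs_i$ of $V_1$. By
inclusion--exclusion over the partitions of $\{1,\dots,m\}$, this is a fixed
combination of products of at most $m$ sums \eqref{ideal.sum}. So it is given by
diagrams with $O(\nu+n^2)$ edges. Adding the terms, we get $\sum_\sigma\sigma(t)$.
This is a fixed positive multiple of $t$ if $\fg_\Lambda\cong\fg$, and is an
empty sum if $\fg$ is not an ideal of $\fg_\Lambda$.
\end{proof}

Fix a simply laced root system $R$ of rank $r\le n$, possibly empty, with an
ordered base. If $R(\Lambda)\cong R$, a \textit{marking} of $\Lambda$ is an
ordered base $\alpha_1,\dots,\alpha_r$ of $R(\Lambda)$ with the same Gram
matrix.

\begin{Def}
We call the factors of $V_{A_1}\otimes\dots\otimes V_{A_m}$ \textit{lines}. For
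a marked lattice we consider the following operators, in which an upper index
shows the line acted on and $i=j$ is allowed:
\begin{itemize}
\item the \textit{gates} $G_b^{ij}=\sum o(v)^i\,o(v^*)^j$, where
$\cas_b=\sum v\otimes v^*$;
\item the operators $\alpha_k(0)^i$ for $1\le k\le r$;
\item $\Delta^{ij}=\sum o(x)^i\,o(x^*)^j$, the sum being over dual bases of
$\fg_\Lambda$ for $\langle\ ,\ \rangle$.
\end{itemize}
A \textit{circuit of length at most $l$} is a linear combination of words of
length at most $l$ in these operators, with coefficients independent of the
marked lattice.
\end{Def}

\begin{Prop}\label{circuit}
For a circuit $X$ of length at most $l$ on $m$ lines, there is an amplitude
$\Phi$ of size $O(m+l+n^2)$ such that
$$
\Phi(\Lambda)=\sum_{\text{markings of }\Lambda}\Tr X
\qquad\text{if }R(\Lambda)\cong R,
$$
and $\Phi(\Lambda)=0$ if no union of components of $R(\Lambda)$ is isomorphic
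to $R$.
\end{Prop}

\begin{proof}
We may assume that $X$ is a word. Let $\fg$ be the semisimple algebra with root
system $R$. Replace each $\alpha_k(0)$, and both halves of each $\Delta^{ij}$,
by the zero modes of independent variables in $\fg_\Lambda$. The trace becomes a
multilinear form $B$ in $\nu\le2l$ variables. It is invariant under inner
automorphisms, because these extend to $V$ and preserve every $\cas_b$.

There is a fixed $t\in\fg^{\otimes\nu}$ with $\Tr X=B(\varphi(t))$, where
$\varphi\colon\fg\to\fg_\Lambda$ is any isomorphism taking the simple coroots
to the marking. As the marking varies, $\varphi$ meets each class modulo inner
automorphisms equally often. Hence the sum over markings is
$|\Aut(R)|\cdot B(\varphi(\bar t))$, where $\bar t$ is the projection of $t$ onto
the $\Aut(\fg)$-invariants. Now substitute for $\varphi(\bar t)$ the diagrams of
Lemma \ref{diagram}. The trace over the tensor product is a product of $m$
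traces, and each gate and each edge of a diagram is one pair of variables.
\end{proof}

The operator $-G_1^{ij}-\Delta^{ij}$ involves only the center of $V_1$. Adding a
fixed combination of the $\alpha_k(0)^i\alpha_{k'}(0)^j$, we get a circuit
$H^{ij}$ of length at most $2$ which acts by the inner product of the momenta of
the lines $i$ and $j$.

\subsection{Linear independence}

We can now prove the result on which our lower bounds rest.

\begin{Thm}\label{indep}
There is an absolute constant $C\ge1$ with the following property. If
$g\ge Cn^2$, then the theta series of pairwise non-isometric even lattices of
rank $n$ are linearly independent on $\J_g$.
\end{Thm}

\begin{proof}
Let $\cS$ be a nonempty finite set of pairwise non-isometric even lattices of
rank $n$. By Lemma \ref{kill}, it is enough to find an amplitude of size
$O(n^2)$ which is nonzero at exactly one member of $\cS$.

Let $R$ be a root system of maximal rank $r$ among the $R(\Lambda)$ with
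$\Lambda\in\cS$. The amplitudes of Proposition \ref{circuit} vanish at the
members of $\cS$ with any other root system. So we may assume that all members
have root system $R$, and work with circuits. We proceed in five steps.

\begin{Step}[Choice of frames]
We define nonempty finite sets $\cF_j$, for $r\le j\le n$, of tuples
$f=(\Lambda;\alpha_1,\dots,\alpha_j)$ with $\Lambda\in\cS$ and linearly
independent $\alpha_k\in\Lambda$. We call them \textit{frames}. For a frame we
write $W_k$ for the real span of $\alpha_1,\dots,\alpha_k$, and
$$
\tau_k(\beta)=(\langle\alpha_1,\beta\rangle,\dots,\langle\alpha_k,\beta\rangle).
$$
Tuples of numbers are ordered lexicographically, by $\prec$.

Let $\cF_r$ consist of all marked members of $\cS$, and put
$a_1=\dots=a_r=1$. Given $\cF_{j-1}$, consider all pairs of a frame in
$\cF_{j-1}$ and a vector $\beta\in\Lambda\setminus W_{j-1}$. Let $a_j$ be the
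least value of $Q(\beta)$ over all these pairs. Among the pairs with
$Q(\beta)=a_j$, keep those for which $\tau_{j-1}(\beta)$ is largest, and set
$\alpha_j=\beta$. They form $\cF_j$.

All frames in $\cF_j$ have the same Gram matrix, and
$2\le a_{r+1}\le a_{r+2}\le\cdots$. For a frame in $\cF_j$ and $r<k\le j$, the
construction gives the following.
\begin{enumerate}
\item[(F1)] Every $\gamma\in\Lambda$ with $Q(\gamma)<a_k$ lies in $W_{k-1}$.
\item[(F2)] If $0\ne\gamma\in\Lambda\cap W_{k-1}$ and
$Q(\alpha_k+\gamma)\le a_k$, then $\tau_{k-1}(\gamma)\prec0$.
\end{enumerate}
For each $k>r$ we use a line $V_{a_k}$, numbered $k$. To $f\in\cF_j$ we attach
the vector $e_f=e^{\alpha_{r+1}}\otimes\dots\otimes e^{\alpha_j}$.
\end{Step}

\begin{Step}[Measuring inner products]
A gate $G_b$ between two different lines is a sum of terms indexed by the
$\gamma\in\Lambda$ with $Q(\gamma)\le b$. The term $\gamma$ adds $\gamma$ to the
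momentum of one line and subtracts it from that of the other.

\begin{Claim}\label{binomial}
The term $\gamma=0$ of $G_b$ multiplies $e^\alpha\otimes e^\beta$ by
$(-1)^b\binom{\langle\alpha,\beta\rangle}{b}$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{binomial}]
For $v=h_1(-m_1)\cdots h_p(-m_p)\vac$, the operator $o(v)$ multiplies
$e^\alpha$ by $\prod_i(-1)^{m_i-1}\langle h_i,\alpha\rangle$. The monomials
formed from an orthonormal basis are orthogonal, and a factor $h(-m)^p$
contributes $p!\,(-m)^p$ to $(v,v)$. So the generating series of our scalars is
$$
\exp\Bigl(-\sum_{m\ge1}\langle\alpha,\beta\rangle\frac{z^m}{m}\Bigr)
=(1-z)^{\langle\alpha,\beta\rangle}.\qedhere
$$
\end{proof}

Add a line $y$ of weight $A$. Let $t=(t_1,\dots,t_j)\in\Z^j$ be
\textit{admissible}, by which we mean that $|t_k|\le a_k$ for all $k$. Put
$$
\phi_k(x)=\prod_{|s|\le a_k,\ s\ne t_k}\frac{x-s}{t_k-s},
$$
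a polynomial of degree $2a_k$. For $k\le r$ let $D_k=\phi_k(\alpha_k(0)^y)$.
For $k>r$ we have $2a_k\le4(a_k-1)$, so $\phi_k$ is a product of four
polynomials of degree less than $a_k$. Write each of them as a combination of
the $(-1)^b\binom xb$ with $b<a_k$, and replace $(-1)^b\binom xb$ by
$G_b^{ky}$. Let $D_k$ be the product of the four resulting operators. Then
$$
D(t)=D_j\cdots D_1
$$
is a circuit of length at most $4j$, however large the $a_k$ are.

\begin{Claim}[Rigidity]\label{rigid}
Let $f\in\cF_{j'}$ with $r\le j\le j'$, and let $t\in\Z^j$ be admissible. Let
$L\subset\Lambda\cap W_j$ be a subgroup which contains
$\alpha_1,\dots,\alpha_j$, and also contains $\Lambda\cap W_{j-1}$ if $j>r$.
Let $\beta\in\Lambda$ satisfy $Q(\beta)=A$. Suppose that every
$\beta'\in\beta+L$ has $Q(\beta')\ge A$, with $\tau_j(\beta')\preceq t$ in case
of equality. Then
$$
D(t)(e_f\otimes e^\beta)=
\begin{cases}
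e_f\otimes e^\beta&\text{if }\tau_j(\beta)=t,\\
0&\text{otherwise.}
\end{cases}
$$
\end{Claim}

\begin{proof}[Proof of Claim \ref{rigid}]
From $Q(\beta\pm\alpha_k)\ge Q(\beta)$ we get
$|\langle\alpha_k,\beta\rangle|\le a_k$. So it is enough to show that $D_k$
multiplies $e_f\otimes e^\beta$ by $\phi_k(\langle\alpha_k,\beta\rangle)$,
provided that $\tau_{k-1}(\beta)=(t_1,\dots,t_{k-1})$. This is clear for
$k\le r$.

Let $k>r$, and suppose that a term $\gamma\ne0$ of some $G_b^{ky}$ with $b<a_k$
does not annihilate $e_f\otimes e^\beta$. Then
$Q(\alpha_k+\gamma)\le a_k$ and $Q(\beta-\gamma)\le A$. By (F1) we have
$\gamma\in\Lambda\cap W_{k-1}\subset L$, and by (F2) we have
$\tau_{k-1}(\gamma)\prec0$. Hence $Q(\beta-\gamma)=A$ and
$\tau_j(\beta-\gamma)\succ t$, against the hypothesis. So only the terms
$\gamma=0$ act, and Claim \ref{binomial} applies.
\end{proof}
\end{Step}

\begin{Step}[Projection onto the frames]
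We construct circuits $P_j$ of length $O(j^2)$ on the lines $r+1,\dots,j$, with
the following property for each marked member of $\cS$. The operator $P_j$ fixes
$e_f$ for every $f\in\cF_j$ which extends the marking, and it annihilates the
subspaces with all other tuples of momenta.

We start with $P_r=1$. Given $P_j$ with $j<n$, add a line $y=j+1$ of weight
$a_{j+1}$. The squared distance from a vector $\beta$ to $W_j$ is
$\langle\beta,\beta\rangle$ minus a quadratic form in $\tau_j(\beta)$, and this
form is the same for all frames. So the operators $H^{yy}$, $H^{ky}$ and
$\alpha_k(0)^y$ give a circuit $N$ of bounded length which acts on
$e_f\otimes V^\beta_{a_{j+1}}$ by this squared distance. It annihilates the
terms with $\beta\in W_j$. For the other $\beta$, the minimality of $a_{j+1}$
shows that $V^\beta_{a_{j+1}}$ is zero unless $Q(\beta)=a_{j+1}$, and then it is
$\C e^\beta$.

Let $t$ be the common value of $\tau_j(\alpha_{j+1})$ on $\cF_{j+1}$. It is
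admissible, since $Q(\alpha_{j+1}\pm\alpha_k)\ge a_{j+1}$. By the definition of
$\cF_{j+1}$, Claim \ref{rigid} applies to all the remaining $\beta$, with
$L=\Lambda\cap W_j$. The squared distance from $\alpha_{j+1}$ to $W_j$ is a
constant $\delta>0$ on $\cF_{j+1}$. Therefore
$$
P_{j+1}=\delta^{-1}D(t)\,N\,(P_j\otimes1)
$$
has the required property.
\end{Step}

\begin{Step}[Testing membership in the lattice]
A frame in $\cF_n$ may generate a proper sublattice of $\Lambda$, so we have not
yet isolated a lattice. Since the Gram matrices agree, we may identify the
vectors $\alpha_1,\dots,\alpha_n$ of all frames with one basis of a fixed
Euclidean space $E$. Each $f\in\cF_n$ then gives a lattice $\Lambda_f\subset E$.
Choose $\Lambda_0$ among the $\Lambda_f$ so that the sequence of the covolumes
of $\Lambda_0\cap W_r,\dots,\Lambda_0\cap W_n$ is lexicographically least. Put
$\cG_{r-1}=\cF_n$, and
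$$
\cG_j=\{f\in\cF_n\mid\Lambda_f\cap W_j=\Lambda_0\cap W_j\}
\qquad(r\le j\le n).
$$

For an extra line $y$ of weight $A$ and an admissible $t\in\Z^j$, let $X(A,t)$
be the partial trace of $D(t)$ over $y$. Every $e_f$ with $f\in\cF_n$ is an
eigenvector of $X(A,t)$. Indeed, by (F1) a nonzero component of $X(A,t)e_f$ has
momenta $\alpha_k+\gamma_k$ with $\gamma_k\in\Lambda_f\cap W_{k-1}$. By (F2)
each $\gamma_k$ is either zero or satisfies $\tau_n(\gamma_k)\prec0$. Gates
conserve the total momentum, and the trace leaves that of $y$ unchanged, so
$\sum\gamma_k=0$. Hence all $\gamma_k$ vanish. We denote the eigenvalue by
$x_{A,t}(f)$.

\begin{Claim}\label{member}
Let $r\le j\le n$ and $\beta\in W_j$. On $\cG_{j-1}$, the indicator function of
the condition $\beta\in\Lambda_f$ is a linear combination of the functions
$x_{A,t}$ with $A\ge0$ and $t\in\Z^j$ admissible.
\end{Claim}

\begin{proof}[Proof of Claim \ref{member}]
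Call $(\tau_j(p),Q(p))$ the \textit{type} of $p\in E$. We can write
$x_{A,t}(f)$ as a sum over the $p\in\Lambda_f$ with $Q(p)\le A$, whose term $p$
is the trace of the diagonal block of $D(t)$ on $e_f\otimes V_A^p$.

We first show that, for $f\in\cG_{j-1}$, this term depends only on the type of
$p$. If $j=r$, there are no gates and this is clear. If $j>r$, the gates
exchange only momenta in $K=\Lambda_0\cap W_{j-1}$. This is a primitive
sublattice of every $\Lambda_f$, so we may choose the signs $\varepsilon$ of the
various $\Lambda_f$ to agree on $K$. In the diagonal block each line receives
momenta $\gamma_1,\gamma_2,\dots\in K$ with sum zero. So the product of the
signs along it is $\prod_{i>i'}\varepsilon(\gamma_i,\gamma_{i'})$, whatever its
initial momentum is. Apart from these signs, the term is given by a formula
which is invariant under the orthogonal transformations of $E$ fixing $W_j$
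pointwise. Two vectors of the same type differ by such a transformation, which
proves the assertion. We denote the term by $w_{A,t}(s,B)$ when $p$ has type
$(s,B)$.

Now let $(d_f)_{f\in\cG_{j-1}}$ satisfy $\sum_fd_f\,x_{A,t}(f)=0$ for all $A$
and all admissible $t$. Put
$$
d(s,B)=\sum_fd_f\cdot\#\{p\in\Lambda_f\text{ of type }(s,B)\}.
$$
The only vector of $E$ with the type of $\beta$ is $\beta$ itself. So, by linear
duality, it is enough to show that all $d(s,B)$ vanish.

Suppose not. Among the types with $d(s,B)\ne0$, let $A$ be the least value of
$B$, and let $t$ be the largest $s$ with $d(s,A)\ne0$. Let $L$ be the root
lattice if $j=r$, and $L=K+\Z\alpha_j$ if $j>r$. Translation by an element of
$L$ preserves every $\Lambda_f$ with $f\in\cG_{j-1}$. Since $L\subset W_j$, it
changes the type of a vector in a way which depends only on that type. Hence it
preserves the function $d$.

Let $p\in\Lambda_f$ have a type $(s,A)$ with $d(s,A)\ne0$. By what we just said,
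every $p'\in p+L$ has $Q(p')\ge A$, and $\tau_j(p')\preceq t$ in case of
equality. Taking $s=t$ and $p'=p\pm\alpha_k$, we see that $t$ is admissible.
Then Claim \ref{rigid} shows that $w_{A,t}(s,A)$ is $1$ for $s=t$, and $0$ for
the other $s$ with $d(s,A)\ne0$. Therefore
$$
0=\sum_fd_f\,x_{A,t}(f)=\sum_{s,\ B\le A}d(s,B)\,w_{A,t}(s,B)=d(t,A),
$$
which is a contradiction.
\end{proof}
\end{Step}

\begin{Step}[Isolating one lattice]
Choose a basis $\beta_1,\dots,\beta_n$ of $\Lambda_0$ whose first $j$ members
form a basis of $\Lambda_0\cap W_j$ for each $j\ge r$. Let $f\in\cG_{j-1}$. If
$\Lambda_f$ contains $\beta_1,\dots,\beta_j$, then $\Lambda_f\cap W_j$ contains
$\Lambda_0\cap W_j$, and the two are equal by the minimality of the covolumes.
So $f\in\cG_j$ if and only if $\Lambda_f$ contains $\beta_1,\dots,\beta_j$.

Apply Claim \ref{member} to $\beta_i$ with $j=\max(i,r)$. We get a combination
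$X_i$ of operators $X(A,t)$ whose eigenvalue on $\cG_{j-1}$ is the indicator
function of $\beta_i\in\Lambda_f$. By induction on $j\ge r$, the eigenvalue of
$X_1\cdots X_j$ is the indicator function of $\cG_j$ on the whole of $\cF_n$.
Hence, for $\Lambda\in\cS$,
$$
\sum_{\text{markings of }\Lambda}\Tr(X_1\cdots X_nP_n)
$$
is the number of frames in $\cG_n$ which belong to $\Lambda$. It is positive if
$\Lambda\cong\Lambda_0$ and zero otherwise.

If we use a separate extra line for each $X_i$, this trace is a linear
combination of traces of circuits of length $O(n^2)$ on at most $2n$ lines. By
Proposition \ref{circuit}, the sum is the value of an amplitude of size
$O(n^2)$.
\end{Step}

This is the amplitude we were looking for, and Theorem \ref{indep} follows.
\end{proof}

\begin{Rem}
The weights $a_k$ and $A$ in the proof depend on $\cS$ and are unbounded. Only
the numbers of lines and gates are bounded. This is why the genus in
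Theorem \ref{indep} does not depend on the determinants of the lattices, a point
which is essential in the next section.
\end{Rem}

\section{Relations of arbitrary level}\label{sec.level}

\subsection{Reduction to even lattices}

\begin{Def}
A \textit{theta form of rank $n$} on $\fH_g$ is a finite linear combination of
series
$$
\sum_{X\in X_0+L^g}\e(T(X)),
$$
where $L$ is a lattice of rank $n$ with rational inner products and
$X_0\in(L\otimes\Q)^g$. Both $L$ and $X_0$ may vary from term to term.
\end{Def}

Theta constants are theta forms of rank $1$, and ranks add under
multiplication. So a Schottky relation of degree $n$ is a theta form of rank
$n$.

\begin{Thm}\label{theta.form}
If a nonzero theta form of rank $n$ vanishes on $\J_g$, then $g<4Cn^2$, where
$C$ is the constant of Theorem \ref{indep}.
\end{Thm}

\begin{proof}
Let $F=\sum a(T)\e(T)$ be such a form and suppose that $g\ge4Cn^2$. In
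particular $g>2n$. We will produce a nonzero combination of theta series of even
lattices of rank $2n$ which vanishes on $\J_g$, contradicting
Theorem \ref{indep}.

For $U\in\SL_g(\Z)$ put $(F|U)(\Omega)=F(U\Omega U^t)$. This operation replaces
$\e(T(X))$ by $\e(T(XU))$. The locus $\J_g$ is stable under these maps and under
translation by integral symmetric matrices. We call a symmetric matrix
\textit{even} if it is integral with even diagonal.

All $T$ with $a(T)\ne0$ are rational and positive semidefinite, of rank at most
$n$. After replacing $F$ by some $F|U$, we may assume that $a(T_0)\ne0$ for a
matrix $T_0=T_1\oplus0$ with $T_1$ of size $n$. Choose $N\ge2$ such that
$F|U=F$ whenever $U\equiv1\bmod N$.

Choose a symmetric matrix $S'$ of size $n$ such that $S'+T_1$ is even, the
off-diagonal entries of $S'$ exceed $\tr T_1$, and any two of its diagonal
entries differ by more than $2\tr T_1$. Let $K=\bigoplus\Z\kappa_i$ be the
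lattice with Gram matrix $S=S'+2mI$. We take the integer $m$ so large that $S$
is positive definite and every nonzero $y\in K$ with
$\langle y,y\rangle\le\max_i(S+T_1)_{ii}$ is one of the $\pm\kappa_i$. Put
$Y_0=(\kappa_1,\dots,\kappa_n,0,\dots,0)\in K^g$, and
$$
\vartheta=\sum_{Y\in Y_0+NK^g}\e(T(Y)),\qquad
F'=\sum_{U\in\SL_g(\Z/N)}(F\vartheta)|U .
$$
Let $F''$ be the part of the Fourier expansion of $F'$ with even $T$. It is an
average of finitely many integral translates of $F'$. So it vanishes on $\J_g$,
and it is invariant under $\SL_g(\Z)$.

\begin{Claim}\label{nonzero}
The coefficient of $F''$ at $(S+T_1)\oplus0$ is a positive multiple of $a(T_0)$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{nonzero}]
A contribution comes from a class $U$, a tuple $Y=(y_1,\dots,y_g)$ with
$Y\equiv Y_0U\bmod N$, and the coefficient of $F|U$ at
$T=((S+T_1)\oplus0)-T(Y)$. Here $T$ must be positive semidefinite. Hence $y_i=0$
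for $i>n$, and then $y_1,\dots,y_n$ generate $K/NK$. By the choice of $m$, they
are a permutation of $\kappa_1,\dots,\kappa_n$ up to signs.

It follows that $\tr T=\tr T_1$. So all entries of $T-T_0=(S\oplus0)-T(Y)$ have
absolute value at most $2\tr T_1$. By the choice of $S'$, the permutation is
trivial and all the signs agree. Thus $Y=\pm Y_0$ and $T=T_0$, and the first
$n$ rows of $U$ are $\pm(I,0)$ modulo $N$. Such a class has a representative in
$\SL_g(\Z)$ whose first $n$ rows are exactly $\pm(I,0)$. It satisfies
$U^tT_0U=T_0$, so the coefficient of $F|U$ at $T_0$ is $a(T_0)$. Every
contribution therefore equals $a(T_0)$, and $U=1$ gives one.
\end{proof}

Since $F'$ is a theta form of rank $2n$, we can write, after passing to small
enough sublattices,
$$
F''=\sum_L\ \sum_{X\in(L^*)^g}\varphi_L(X\bmod L)\,\e(T(X)).
$$
Here $L$ runs over finitely many even lattices of rank $2n$, and $L^*$ is the
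dual lattice. The function $\varphi_L$ is supported on the $X$ for which $T(X)$
is even, that is, on the $X$ which generate together with $L$ an even lattice
$\Lambda_X$. By averaging we may assume that $\varphi_L$ is invariant under
$\SL_g(\Z)$.

If a finite abelian group can be generated by fewer than $g$ elements, then
$\SL_g(\Z)$ acts transitively on its generating $g$-tuples. As $g>2n$, the value
$\varphi_L(X)$ therefore depends only on $\Lambda_X$. By M\"obius inversion on
the finite set of even lattices $\Lambda\supset L$, the function $\varphi_L$ is
a combination of the indicator functions of the sets $\Lambda^g$. So $F''$ is a
combination of the $\Theta_\Lambda$, and it is nonzero by Claim \ref{nonzero}.
\end{proof}

\subsection{The lower bound}

To pass to modular forms we use the structure theorem for singular forms.

\begin{Fac}[{\cite{Ho}, \cite{Fr}}]\label{singular}
Let $1\le n\le g/2$. Every scalar holomorphic Siegel modular form of degree $g$
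and weight $n/2$ for a congruence subgroup of $\Sp_{2g}(\Z)$, with the theta
multiplier if $n$ is odd, is a theta form of rank $n$.
\end{Fac}

\begin{Cor}\label{lower}
Put $c=1/(2\sqrt C)$.
\begin{enumerate}
\item Every Schottky relation in genus $g$ has degree greater than $c\sqrt g$.
\item If a nonzero Siegel modular form of weight $n/2$ for any congruence
subgroup vanishes on $\J_g$, then $n>c\sqrt g$.
\end{enumerate}
\end{Cor}

\begin{proof}
The first assertion follows from Theorem \ref{theta.form}. So does the second
when $n\le g/2$, by Fact \ref{singular}. If $n>g/2$, it holds because
$c\le1/2$.
\end{proof}

\section{Existence of relations of small degree}\label{sec.exist}

We show that there are more even unimodular lattices of rank about $12\sqrt g$
than there is room for on $\J_g$. To bound the Hilbert function of $\J_g$ we use
the Arakelov inequality.

\begin{Fac}[{\cite{Ar}, \cite{Del}}]\label{arakelov}
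Consider a semistable family of curves of genus $g$ over a smooth connected
projective curve. If it is smooth over a Zariski open subset $B$ with
$\chi(B)<0$, then its Hodge line bundle has degree at most $g\,|\chi(B)|/2$.
\end{Fac}

\begin{Prop}\label{hilbert}
Let $g\ge4$ and $k\ge1$, and put $d=\lfloor(g+3)/2\rfloor$ and $b=2g+2d-2$. The
restrictions to $\J_g$ of the modular forms of weight $k$ for $\Sp_{2g}(\Z)$
span a space of dimension at most $(d^2kgb)^b$.
\end{Prop}

\begin{proof}
Let $\mathcal{U}\subset\C^b$ be the space of $b$ distinct ordered points, and
let $\mathcal{H}\to\mathcal{U}$ be the Hurwitz space of connected covers of
$\mathbb{P}^1$ of degree $d$ simply branched over them. It is a finite \'etale
cover of degree at most $d^{2b}$, since a cover is determined by $b$
transpositions. It carries a family of curves of genus $g$, which dominates the
moduli space because $2d\ge g+2$ (cf.\ \cite[Chapter XXI]{ACG}).

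Let $F$ be a form of weight $k$. Fix all coordinates on $\mathcal{U}$ but one.
Let $B$ be a connected component of the preimage in $\mathcal{H}$ of the
resulting punctured line, and let $m$ be its degree over the line. Then
$|\chi(B)|=m(b-2)$. After a finite \'etale base change of $B$, the family has
semistable reduction, and $F$ extends to a section of the $k$-th power of the
Hodge line bundle. Such a base change multiplies $\chi(B)$ and the number of
zeros of $F$ by the same factor. So, by Fact \ref{arakelov}, either $F$ vanishes
identically on $B$ or it has fewer than $m\cdot kgb$ zeros there.

Take disjoint sets $S_1,\dots,S_b\subset\C$ with $kgb$ elements each. Suppose
that $F$ vanishes at all points of $\mathcal{H}$ over
$S_1\times\dots\times S_b$. We show by induction on $i$ that it vanishes over
$\mathcal{U}\cap(\C^i\times S_{i+1}\times\dots\times S_b)$. Fix general values
of the first $i-1$ coordinates, and values of the last $b-i$ coordinates in
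$S_{i+1},\dots,S_b$. On each component $B$ over the remaining line, $F$ has
$m\cdot kgb$ zeros above $S_i$, so it vanishes identically. Continuity completes
the induction step.

For $i=b$ we conclude that $F$ vanishes on $\J_g$. Thus the restriction of a
form to $\J_g$ is determined by its values at no more than $d^{2b}(kgb)^b$
points.
\end{proof}

\begin{Thm}\label{upper}
Let $g$ be large, and let $n$ be the largest multiple of $8$ with
$n\le12\sqrt g$. Some linear combination of the theta series of the even
unimodular lattices of rank $n$ vanishes on $\J_g$ but not on $\fH_g$.
\end{Thm}

\begin{proof}
The number of classes of such lattices is at least their mass, which by the
Minkowski--Siegel formula (cf.\ \cite[Chapter V]{Se}) is
$$
\frac{|B_{n/2}|}{n}\prod_{1\le j<n/2}\frac{|B_{2j}|}{4j},
$$
where the $B_{2j}$ are the Bernoulli numbers. Its logarithm is
$(\frac14+o(1))n^2\log n=(18+o(1))\,g\log g$.

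The theta series are modular forms of weight $k=n/2$ for $\Sp_{2g}(\Z)$. Since
$b\le3g+1$, the logarithm of the bound in Proposition \ref{hilbert} is
$(\frac{27}{2}+o(1))\,g\log g$. So the theta series are linearly dependent on
$\J_g$. They are linearly independent on $\fH_g$, because $g\ge n$: the Gram
matrix of a basis of one of the lattices, completed by zeros, occurs in the
theta series of that lattice and of no other.
\end{proof}

Putting the two bounds together, we get the result stated in the introduction.

\begin{Cor}\label{main}
For all large $g$, the least degree $d(g)$ of a Schottky relation satisfies
$$
c\sqrt g<d(g)\le12\sqrt g .
$$
The same inequalities hold for twice the least weight of a nonzero Siegel
modular form vanishing on $\J_g$, for each congruence subgroup.
\end{Cor}

\begin{proof}
The lower bounds are Corollary \ref{lower}. The form in Theorem \ref{upper} has
weight $n/2$ and level one. Every even lattice of rank $n$ has a sublattice of
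finite index with an orthogonal basis. Summing over its cosets, we see that the
theta series is a homogeneous polynomial of degree $n$ in the theta constants
$\theta[a,0](m\Omega)$. So the form in Theorem \ref{upper} is a Schottky
relation of degree $n$.
\end{proof}

\begin{Rem}
Theorem \ref{upper} also shows that the order $n^2$ in Theorem \ref{indep}
cannot be lowered, even for unimodular lattices. We have not tried to optimize
the constants, and we do not know whether $d(g)/\sqrt g$ converges. If only the
classical theta constants, with $m=1$ and half-integral characteristics, are
allowed, our lower bound still applies, but we do not know whether it has the
right order.
\end{Rem}

\end{document}
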